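# The generalized Lax conjecture holds in four variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hyperbolicity cone of every hyperbolic form in four variables is spectrahedral, with no restriction on the degree or the singularities. Equivalently, every rigidly convex subset of $\mathbb R^3$ is a spectrahedron.

## 1. Introduction

A real form $h$ is *hyperbolic* with respect to $e$ if $h(e)\ne0$ and $t\mapsto h(\xi-te)$ has only real roots for every real $\xi$. The $\xi$ for which these roots are nonnegative form the closed convex *hyperbolicity cone* $C(h,e)$ [G]. The generalized Lax conjecture asserts that this cone is *spectrahedral*: it equals $\{\xi:\mathbf L(\xi)\succeq0\}$ for some real symmetric matrix $\mathbf L$ of linear forms (a *pencil*).

The best previous results are as follows.

- The conjecture holds in three variables, by Helton and Vinnikov [HV, LPR].
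- It holds for cubics in four variables [BK] and in five variables [N]. It also holds for the specialized Vámos quartic in four variables [K1], although no power of that quartic is a definite determinant.
- Kummer and Netzer [KN] proved it for strictly hyperbolic forms, that is, for hypersurfaces without real singular points.
- It is false in general, by a recent counterexample of OpenAI [O]; see also [SS].

Nuij [Nu] showed that every hyperbolic hypersurface is a limit of strictly hyperbolic ones, and Kummer and Shamovich [KS1] studied such deformations in arbitrary codimension. Spectrahedrality need not pass to the limit, because the pencils can grow without bound. The remaining question is therefore in which dimensions real singularities obstruct it. We show that on surfaces they never do.

**Theorem.** *Let $h$ be a real form in four variables, hyperbolic with respect to $e$. There is a real symmetric pencil $\mathbf L$ with $\mathbf L(e)\succ0$ such that $h$ divides $\det\mathbf L$ and*
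$$C(h,e)=\{\xi\in\mathbb R^4:\mathbf L(\xi)\succeq0\}.$$

**Corollary.**

1. *A subset of $\mathbb R^3$ with nonempty interior is a spectrahedron if and only if it is rigidly convex in the sense of [HV].*
2. *Every real stable polynomial in three variables divides a polynomial $\det(A_0+x_1A_1+x_2A_2+x_3A_3)$, where the $A_j$ are real symmetric, $A_1,A_2,A_3\succeq0$ and $A_1+A_2+A_3=I$.*

Both parts follow by homogenizing. In (2), the homogenization is hyperbolic with respect to $(0,1,1,1)$ and its cone contains $\{0\}\times\mathbb R^3_{\ge0}$ [BB].

To my knowledge, two much weaker statements were also open in four variables. One is that the cone is a projection of a spectrahedron. The other is that some multiple of $h$ is a definite determinant. Both were known under smoothness hypotheses [NS, K2].

**Method.** We follow the scheme of [KN]. One constructs a field of supporting functionals on the complex points of the surface, and turns it into a pencil by a Hermitian Positivstellensatz. Three new ingredients handle the singularities.

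1. The surface has a definite symmetric representation by a vector bundle (§3). The construction uses trace forms, in the spirit of [H, KS2, HK].
2. For an extremal choice of this bundle, the representation yields a linear pencil on every real plane meeting the cone, including supporting planes (§4). This controls edges and other flat directions exactly, however degenerate they are (§7).
3. A gluing lemma combines local certificates of positivity with nontrivial vanishing ideals, uniformly over the cone (§5).

The proof gives no bound on the size of $\mathbf L$.

## 2. Reductions and contact lines

Put $V=\mathbb R^4$, $C=C(h,e)$ and $X=\{h=0\}\subset\mathbb P^3$. By taking direct sums of pencils, we may assume that $h$ is irreducible over $\mathbb R$ and $h(e)=1$. Then $h$ is irreducible over $\mathbb C$: a complex factor normalized at $e$ is real-rooted on every line $\xi+\mathbb Re$, hence real.

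If $X$ is a cone, then $h$ depends on at most three real linear forms and [HV] applies. **We assume from now on that $X$ is not a cone.** Then $X$ contains no plane, and each point lies on only finitely many lines of $X$. Also, $C$ is pointed [G]. Let $\Delta\subset\mathbb P^3(\mathbb R)$ be the image of $C\setminus\{0\}$.

When evaluating pencils, we identify projective lines and planes with linear subspaces. We often use Finsler's lemma: if a Hermitian form is positive definite on the kernel of a positive semidefinite form, then adding a large multiple of the latter makes it positive definite.

A *contact line* is a real line contained in $X$ that meets $\Delta$.

**Lemma 2.1.** *There are only finitely many contact lines.*

*Proof.* Consider the section of $X$ by a real plane through an interior point $\xi$ of $\Delta$. By [HV] and Rellich's theorem on analytic eigenvalues, its real points are locally a union of smooth analytic arcs, none tangent to a line through $\xi$. In particular, at a smooth real point $x\in X$ the functional $\nabla h(x)$ does not change sign on $C$.

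The contact lines form a semialgebraic set. If it is infinite, it contains a real analytic family of distinct lines $\ell_t=\langle a(t),b(t)\rangle$ with $a(t)\in C$. For general $s,t$, the point $x=b(t)+sa(t)$ is smooth on $X$. The function $\nabla h(x)\cdot a(\,\cdot\,)$ vanishes at $t$ without changing sign, so $\nabla h(x)\cdot a'(t)=0$. The tangent plane at $x$ also contains $a$, $b$ and $b'+sa'$. Hence $a',b'$ are dependent modulo $\ell_t$. On a subinterval we obtain an analytic vector $0\neq c(t)\in\ell_t$ with $c'(t)\in\ell_t$.

Since $X$ is neither a cone nor a plane, the $\ell_t$ are the tangent lines of the nonplanar curve $c$. Choose $t_0$ at which $c,c',c'',c'''$ are independent. Take a real plane through $e$ and $c(t_0)$ that does not contain $\ell_{t_0}$. The lines $\ell_t$ meet it in a real arc with an ordinary cusp. This contradicts the first paragraph. ∎

## 3. A symmetric representation by a vector bundle

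Put $d=\deg h$ and $D=4d$.

**Proposition 3.1.** *There are a real algebraic vector bundle $\mathcal E$ of rank $D$ on $\mathbb P^3\setminus\{e\}$ and a symmetric map $\mathcal A:\mathcal E(-1)\to\mathcal E^\vee$ with the following properties.*

- **(A1)** *The sheaf $F=\operatorname{coker}\mathcal A$ is annihilated by $h$.*
- **(A2)** *On every real plane $\Pi\ni e$ there is a real frame of $\mathcal E|_{\Pi\setminus\{e\}}$ in which $\mathcal A$ is a linear pencil, with value $I$ at $e$ and determinant $h^4|_\Pi$. In particular, $\mathcal A$ is positive semidefinite on $C$ and positive definite on its interior.*
- **(A3)** *$\operatorname{Hom}(F_{\mathbb C},\mathcal O_m(-1))=0$ for every complex line $m\subset X$.*

*Proof.* Choose coordinates with $e=(1,0,0,0)$, and let $\pi$ be the projection from $e$ to $\mathbb P^2$. Put $\Bbbk=\mathbb R(\mathbb P^2)$ and $\mathbb K=\mathbb R(X)$. On $\mathbb K(i)^2$ consider the Hermitian form
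$$\langle u,v\rangle=\operatorname{Tr}_{\mathbb K(i)/\Bbbk(i)}(\bar u_1v_1+\bar u_2v_2).$$

A *lattice* is a coherent reflexive subsheaf $E\subset\mathbb K(i)^2$ of full rank on $\mathbb P^2_{\mathbb C}$ such that multiplication by $z_0$ defines a map $T:E\to E(1)$. Lattices are locally free, because $\mathbb P^2$ is a smooth surface. A lattice is determined by its stalks at prime divisors, and finitely many of these can be prescribed freely. The dual lattice $E^\#$ with respect to $\langle\,,\rangle$ is isomorphic to $\bar E^\vee$.

*Step 1: self-dual lattices exist.* Let $\mathfrak p$ be a prime divisor of $\mathbb P^2_{\mathbb R}$, and let $B_{\mathfrak p}$ be the integral closure of its local ring in $\mathbb K$. If $\mathfrak p$ is unramified, then $B_{\mathfrak p}[i]^2$ is self-dual.

If the residue field of $\mathfrak p$ is formally real, then $\mathfrak p$ is unramified (compare [KS2, Theorem 2.19]). To see this, embed the completion of $\Bbbk$ in $R_0((t))$, with $R_0$ real closed and $t$ a uniformizer. By hyperbolicity and Tarski's principle, $h$, as a polynomial in $z_0$, splits in every real closed extension of $\Bbbk$. So both orderings of $R_0((t))$ extend to its splitting field. The only nontrivial formally real finite Galois extensions are obtained by adjoining $\sqrt t$ or $\sqrt{-t}$, and only one ordering extends to each. Hence $h$ splits over $R_0((t))$.

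Now let $\mathfrak p$ be ramified, and let $\mathfrak q$ be a maximal ideal of $B_{\mathfrak p}$. Its residue field is a nonreal function field in one variable over $\mathbb R$. In such a field $-1$ is a sum of two squares [W]. By approximation we can choose $a,b\in B_{\mathfrak p}$ such that $1+a^2+b^2$ generates $\mathfrak q$. Then
$$M_{\mathfrak q}=\begin{pmatrix}1&-a+ib\\a+ib&1\end{pmatrix}
\quad\text{satisfies}\quad M_{\mathfrak q}^*M_{\mathfrak q}=(1+a^2+b^2)I.$$
A product $M$ of such matrices satisfies $M^*M=\varpi I$, where $\varpi$ generates the different. Thus $M^{-1}B_{\mathfrak p}[i]^2$ is self-dual. Together these stalks define a self-dual lattice.

*Step 2: restriction to real lines.* Let $E$ be any self-dual lattice. Its form is positive definite at a general real point, since the fibre of $X$ there consists of real points. Being nondegenerate, it is positive definite at every real point.

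On a real line, a subbundle $\mathcal O(a)$ with $a>0$ would be isotropic, which is impossible. By self-duality, $E$ is therefore trivial on every real line. It follows that $H^0(E(-1))=0$ and $H^2(E(-1))=H^0(E^\vee(-2))^\vee=0$. So $\chi(E(-1))\le0$, and we may **choose a self-dual lattice $E$ that maximizes $\chi(E(-1))$**.

*Step 3: consequence of maximality.* Using $T$, write $E=\pi_*F_+$ for a sheaf $F_+$ on $X_{\mathbb C}$. Suppose that $F_+$ surjects onto $\mathcal O_m(-a)$ for a line $m\subset X$ and some $a\ge1$. Put $\lambda=\pi(m)$. By Step 2, $\lambda\ne\bar\lambda$.

Let $E_1$ be the kernel of $E\to\mathcal O_\lambda(-a)$, and let $E_2=E_1^\#$. Then $E_2/E\cong\mathcal O_{\bar\lambda}(a+1)$. Let $E'$ be the lattice that agrees with $E_1$ at $\lambda$, with $E_2$ at $\bar\lambda$, and with $E$ at all other primes. It is self-dual, and
$$E_1+I_\lambda E_2\subset E'\subset E_2,\qquad E'\cap E=E_1.$$
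So $E'/E_1$ is $\mathcal O_{\bar\lambda}(a)$ or $\mathcal O_{\bar\lambda}(a+1)$. Hence
$$\chi(E'(-1))\ge\chi(E_1(-1))+a=\chi(E(-1))+2a,$$
contradicting maximality.

*Step 4.* Regard $E$ as a real bundle of rank $4d$ with the symmetric form $\operatorname{Re}\langle\,,\rangle$. Let $\mathcal E\cong\mathcal E^\vee$ be its pullback under $\pi$, and put $\mathcal A=z_0-T$. Then $F_{\mathbb C}=F_+\oplus\bar F_+$, which gives (A1) and (A3). The characteristic polynomial of $T$ on the real bundle is $h^4$. Orthonormal frames on real lines give (A2). ∎

Let $\ell$ be a real line meeting $\Delta$. Restricting (A2) from a plane containing $e$ and $\ell$ gives a *standard frame* and a pencil $L_\ell$ on $\ell$. Let $K_\ell\subset\mathbb C^D$ be the common kernel of the matrices of this pencil. It is defined over $\mathbb R$. If $K_\ell\neq0$, then $\ell$ is a contact line.

For $p\in\ell\cap\Delta$ and $q\in\ell(\mathbb C)\setminus\{p\}$, semidefiniteness of $L_\ell(p)$ gives
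$$L_\ell(q)v=0\ \text{ and }\ v^*L_\ell(p)v=0\quad\Longrightarrow\quad v\in K_\ell.\tag{1}$$
If $q$ is nonreal, the first condition implies the second. Consequently $L_\ell=0\oplus L_\ell'$ on $K_\ell\oplus K_\ell^\perp$, with $\det L'_\ell\not\equiv0$. In particular, the map $\mathbb C^D\to H^0(F_{\mathbb C}|_\ell)$ is an isomorphism.

## 4. Pencils on the planes that meet the cone

**Lemma 4.1.** *If a real plane $\Pi$ meets $\Delta$, then $H^0(F|_\Pi(-1))=H^1(F|_\Pi(-1))=0$.*

*Proof.* If $e\in\Pi$, this follows from (A2). Assume $e\notin\Pi$. Symmetry of $\mathcal A$ gives $F|_\Pi\cong\mathcal Ext^1(F|_\Pi,\mathcal O_\Pi(-1))$, so the two groups are Serre dual. It suffices to show that every real section $\sigma$ of $F|_\Pi(-1)$ vanishes.

Using local lifts, $\mathcal A^{-1}\sigma$ and $\sigma^T\mathcal A^{-1}\sigma$ are well defined modulo regular sections of $\mathcal E(-2)$ and $\mathcal O(-3)$, respectively. Since $H^1(\mathcal O_\Pi(-3))=0$, the latter is represented by one rational function $\rho$ of degree $-3$ with denominator $h$.

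Fix $p\in\Pi\cap\Delta$ and a real line $\ell\subset\Pi$ through $p$ that is not contained in $X$. Write $L_\ell=sL_0+tL_1$, where $p=(1:0)$ and $L_0\succeq0$. We have $H^0(F|_\ell(-1))\cong H^1(\mathcal O_\ell(-2))^D$. So for some $c\in\mathbb R^D$, the section $\sigma|_\ell$ is represented by
$$\sigma_1=L_1c/s\ \text{ on }s\ne0,\qquad \sigma_2=-L_0c/t\ \text{ on }t\neq0.$$
Here $\sigma_1-\sigma_2=L_\ell c/(st)$, and therefore
$$\sigma_1^TL_\ell^{-1}\sigma_1-\sigma_2^TL_\ell^{-1}\sigma_2
=\frac{c^TL_1c}{s^2t}-\frac{c^TL_0c}{st^2}.$$
Each term on the left differs from $\rho|_\ell$ by a section that is regular on its chart. So the right side is zero in $H^1(\mathcal O_\ell(-3))$. This gives $c^TL_0c=0$, hence $L_0c=0$. Thus $\mathcal A^{-1}\sigma|_\ell$ has at most a simple pole at $p$ and no other pole.

Suppose $\sigma\ne0$. Let $g=0$ be the polar divisor of $\mathcal A^{-1}\sigma$ on $\Pi$, of degree $n\ge1$. By the last paragraph, all its components are complex lines through $p$. For the same reason, $u=g\mathcal A^{-1}\sigma$ vanishes to order at least $n-1$ at $p$.

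On a component $m$, the restriction $u|_m$ is a well-defined nonzero section of $\mathcal E(n-2)|_m$ that is killed by $\mathcal A$. It defines a nonzero map $F_{\mathbb C}\to\mathcal O_m(n-2)$ vanishing to order at least $n-1$ at $p$. This contradicts (A3). ∎

Fix a contact line $\ell$. Write vectors as $(s,x)\in\ell\oplus\mathbb R^2$. The planes $\Pi_\theta\supset\ell$ are parametrized by $\theta=[x]\in\mathbb P^1$. The sheaves $F|_{\Pi_\theta}$ form a flat family, because $\mathcal A$ is injective on each plane. By semicontinuity, the vanishing in Lemma 4.1 holds on an affine open set $\Theta=\{\delta\ne0\}$, where $\delta(x)$ is a real binary form without real projective zeros. Put
$$B=\{(z,\theta)\in\mathbb P^3\times\Theta:z\in\Pi_\theta\},$$
and let $F_B$ be the pullback of $F$.

**Proposition 4.2.** *The sheaf $F_B$ is generated by real sections $\sigma_1,\dots,\sigma_D$ that restrict to the standard generators on $\ell\times\Theta$. Their relations are given by a real symmetric matrix*
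$$L(s,x)=L_\ell(s)+\Phi(x),$$
*where $\Phi$ is homogeneous of degree one with entries in $\mathbb R[x,1/\delta]$. Moreover:*

- **(a)** *For $\theta\in\Theta$, the restriction $L_\theta$ of $L$ to $\Pi_\theta$ is a linear pencil whose determinant is a nonzero constant times $h^4$.*
- **(b)** *$L$ is positive definite on the interior of $C$.*
- **(c)** *For $k\in K_\ell$, the vector $\Phi(x)k$ is linear in $x$.*
- **(d)** *If $A$ is the matrix of $\mathcal A$ in a local frame, and the columns of $S$ are lifts of the $\sigma_j$, then*
$$L^{-1}=S^TA^{-1}S+R\quad\text{with $R$ regular.}\tag{2}$$

*Proof.* A one-dimensional Cohen–Macaulay sheaf on a plane with the vanishing of Lemma 4.1 has a resolution $0\to\mathcal O(-1)^n\to\mathcal O^n$ [B, §1]. For $F|_{\Pi_\theta}$, comparing determinants gives $n=D$. Restricting this presentation to $\ell$ shows that $H^0(F|_{\Pi_\theta})\to H^0(F|_\ell)$ is onto, hence bijective. Cohomology and base change now give the $\sigma_j$. Locally on $\Theta$, they also give a presentation matrix $N$ that is linear on each plane.

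The expressions $\sigma_j^T\mathcal A^{-1}\sigma_k$ are defined modulo $\mathcal O(-1)$, which has no cohomology on a plane. So they lift uniquely to a real symmetric matrix $\Gamma$ of degree $-1$ on $B$, with denominator $h$. The product $\Gamma N$ is regular of degree zero, hence constant on each plane.

This constant matrix is invertible. Indeed, if $c^T\Gamma N=0$ on a plane, then $\Gamma c=0$. Since the $\sigma_j$ generate, $\mathcal A^{-1}\sum c_j\sigma_j$ is then regular, which forces $c=0$. Thus
$$L=\Gamma^{-1}=N(\Gamma N)^{-1}$$
is a symmetric presentation satisfying (a) and (d). (This is Dixon's classical construction, carried out in a family.) On the plane through $e$, the matrix $L$ is the pencil of (A2). Since $L$ is invertible on the connected interior of $C$, we get (b).

It remains to identify $L$ on $\ell\times\Theta$ and to prove (c). Near any point of $\ell$, choose a frame extending the standard one, and choose $S$ equal to $I$ on $\ell\times\Theta$. Write $SL=AM$ with $M$ regular. Equation (2) gives $I=S^TM+RL$. On $\ell\times\Theta$ we therefore have
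$$M=I-RL,\qquad L=L_\ell-L_\ell RL.$$
By symmetry, $L=0\oplus L'$ there, and $L'^{-1}-L_\ell'^{-1}$ is regular. For fixed $\theta$, this matrix has degree $-1$ and is regular on all of $\ell$, so it is zero. Hence $L=L_\ell(s)+\Phi(x)$.

For (c), use the chart $x_2=\theta x_1$ and put $\varphi(\theta)=\Phi(1,\theta)$. For $k\in K_\ell$ we can write
$$Ak=x_1a_1+x_2a_2,\qquad Mk=k+x_1k',$$
with $a_1,a_2$ regular on an open subset of $\mathbb P^3$ and $k'$ regular on the corresponding part of $B$. Divide $SLk=AMk$ by $x_1$ and restrict to $\ell\times\Theta$. This gives
$$\varphi(\theta)k\equiv a_1+\theta a_2\pmod{\operatorname{im}L_\ell}.\tag{3}$$
So $\varphi''(\theta)k$ maps to zero in $H^0(F_{\mathbb C}|_\ell)$, and hence is zero. ∎

## 5. A birational model and a gluing lemma

Choose a nonzero rational section of $\ker\mathcal A$ on $X$. Taking the closure of a graph, we obtain an irreducible complex projective surface $Y$ and a birational morphism $z:Y\to X$ with two properties.

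- The section spans a line subbundle of $z^*\mathcal E$. We write $w$ for a local generator, so $\mathcal A(z)w=0$.
- For each of the finitely many contact lines $\ell$, the map $\theta$ extends to a morphism $Y\to\mathbb P^1$.

The vector $w$ is a functional on $z^*F$. For a given $\ell$, put $v=(w(\sigma_j))_j=S^Tw$ on $\theta^{-1}(\Theta)$. This vector vanishes nowhere, and $L_\theta(z)v=0$. Define the closed subvarieties
$$Z_\ell=\{y\in Y:z(y)\in\ell,\ w(y)\in K_\ell\},\qquad Z=\bigcup_\ell Z_\ell.$$

**Lemma 5.1.** *The map $\theta$ is real on $Z_\ell$, and the sets $Z_\ell$ are pairwise disjoint.*

*Proof.* Let $y\in Z_\ell$, and choose real coordinates $x$ with $\theta(y)$ finite. For $k\in K_\ell$, the identity $w^TAk=0$ gives $w^T(a_1+\theta a_2)=0$ near $y$. By (3), $w(y)$ lies in the kernel of the linear pencil $\Phi|_{K_\ell\times K_\ell}$ at $(1,\theta(y))$. This pencil is real symmetric and has a definite member, by Proposition 4.2(b). So $\theta(y)$ is real.

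Suppose $y\in Z_\ell\cap Z_m$ with $m\ne\ell$. The two lines span a real plane $\Pi_{\theta_0}$. The vector $w(y)\in K_m$ defines a map $F_{\mathbb C}|_m\to\mathcal O_m$. It sends the sections $\sigma_j$ on that plane to constants $k_j$, so $L_{\theta_0}k=0$ on $m$. Evaluating at $z(y)$ shows that $0\ne k\in K_\ell$. Then $L_{\theta_0}k=0$ on the whole plane, contradicting Proposition 4.2(a). ∎

### Fields and systems

Embed $Y$ in a projective space with coordinates $\zeta$ and homogeneous coordinate ring $\mathbb C[Y]$. We evaluate at representatives with $|\zeta|=1$. Let $\mathcal R_0$ be the algebra of functions on $Y$ generated by the $\zeta_j\bar\zeta_k$. A *field* is a map $G$ from $Y$ to the real dual space $V^\vee$, with coefficients in $\mathcal R_0$, such that
$$G(y)(z(y))=0\quad\text{for all }y\in Y.$$

We need estimates that are uniform in $\xi\in C$. Let $\Xi$ be the relative interior of a compact base of $C$, and let $\mathfrak B$ be the algebra of all bounded complex functions of $\xi\in\Xi$. Its spectrum $\Omega$ is the compact space of ultrafilters on $\Xi$. Elements of $\mathcal R=\mathfrak B\otimes\mathcal R_0$ are continuous functions on $Y\times\Omega$. We regard a field as the element $G(y)(\xi)$ of $\mathcal R$. For a point $P=(y,\omega)\in Y\times\Omega$, we always write $p\in\Delta$ for the limit of $\xi$ along $\omega$.

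Let $\mathcal O_P$ be the homogeneous localization of $\mathfrak B\otimes\mathbb C[Y]$ at $P$. It consists of fractions $a/b$ of forms of equal degree with $b(P)\ne0$. Since $\mathfrak B$ contains all indicator functions, any function of $\xi$ that is bounded on some member of $\omega$ defines an element of $\mathcal O_P$.

A *system* $f$ is a column of forms of equal degree in $\mathfrak B\otimes\mathbb C[Y]$. Its entries generate an ideal $(f)_P\subset\mathcal O_P$. A field $G$ is *$f$-positive at $P$* if
$$G=f^*Hf\quad\text{on all of }Y\times\Xi$$
for some Hermitian matrix $H$ over $\mathcal R$ with $H(P)\succ0$.

Replacing $f$ by $f\otimes\zeta$ preserves its ideals and preserves positivity. So we can raise degrees and concatenate systems. We also note:

$(\ast)$ *If $G=f^*Hf$ for some Hermitian $H$ over $\mathcal R$, and $G(P)>0$, then $G$ is $f$-positive at $P$.*

Indeed, add a large multiple of $|f|^2I-ff^*$ to $H$.

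**Lemma 5.2 (gluing).** *Let $f$ be a system that is nonzero at some point of $Y\times\Omega$. Suppose that for every $y\in Y$ there are a system $f_y$ and a field $G_y$ such that:*

1. *$(f_y)_P\subset(f)_P$ at every $P\in Y\times\Omega$;*
2. *at every $P\in\{y\}\times\Omega$, these two ideals are equal and $G_y$ is $f_y$-positive.*

*Then the Theorem holds for $h$.*

*Proof.* *Step 1: passing to $f$.* Fix $y$. By condition 1 and compactness, there are finitely many forms $b_j$, with no common zero on $Y\times\Omega$, such that the entries of each $b_jf_y$ lie in the ideal generated by $f$. For each $\omega$, the Nullstellensatz shows that the $b_j$ generate $\mathbb C[Y]_n$ for large $n$. This is an open condition on $\omega$, and it persists when $n$ grows. By compactness, the $b_j$ generate $\mathfrak B\otimes\mathbb C[Y]_n$ for some $n$. After raising the degree of $f_y$, we therefore have $f_y=Uf$ for a matrix $U$ of forms.

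Let $P=(y,\omega)$, and write $G_y=f_y^*Hf_y$ with $H(P)\succ0$. Condition 2 gives $bf=U'Uf$ with $b(P)\neq0$. The matrix
$$U^*HU+(bI-U'U)^*(bI-U'U)$$
shows that $G_y$ is $f$-positive at $P$.

*Step 2: gluing.* Combine finitely many of these matrices using indicator functions in $\mathfrak B$. We get $G_y=f^*H_yf$ with $H_y\succ0$ on $W_y\times\Omega$, for some neighbourhood $W_y$ of $y$. Take a partition of unity subordinate to finitely many $W_{y_j}$. By Stone–Weierstrass, approximate it by real functions $\psi_j\in\mathcal R_0$. For a close approximation, $G=\sum\psi_jG_{y_j}$ is a nonzero field, and $G=f^*Hf$ with $H\succ0$ on all of $Y\times\Omega$.

*Step 3: sums of squares.* Write $H$ as a matrix of forms of bidegree $(k,k)$ in $(\zeta,\bar\zeta)$, with $k$ large. Add a large multiple of $\sum|g_j|^2I$, where the $g_j$ are equations of degree $k$ defining $Y$. This makes $H$ positive definite for all $\zeta\ne0$ and all $\omega$.

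The theorem of Quillen and Catlin–D'Angelo [Q, CD] says that such a matrix, with complex coefficients, satisfies $|\zeta|^{2n}H=Q(\zeta)^*Q(\zeta)$ for large $n$, where $Q$ is a matrix of holomorphic forms. One $n$ works for all $\omega$. To see this, apply the theorem to $H-\varepsilon|\zeta|^{2k}I$. The coefficient matrix of $|\zeta|^{2n}H$ is then positive definite. This condition is open in $\omega$ and persists when $n$ grows.

Consequently there is an $n$ such that, for every $\xi\in\Xi$, the function $G(\cdot)(\xi)$ is a sum of squared moduli of elements of $\mathbb C[Y]_n$.

*Step 4: the pencil* (as in [KN]). Let $\mu$ be a basis column of $\mathbb C[Y]_n$. By polarization on the smooth locus of the affine cone over $Y$, a local relation $\sum\bar\mu_ju_j=0$ with holomorphic $u_j$ forces all $u_j=0$. Hence
$$G(y)(\xi)=\mu^*\mathbf L(\xi)\mu$$
for a unique Hermitian matrix $\mathbf L(\xi)$. This matrix is linear in $\xi$, not identically zero, and positive semidefinite on $C$. The same polarization turns $G(y)(z(y))=0$ into $\mathbf L(z(y))\mu(y)=0$.

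Since $e$ is interior to $C$, the kernel of $\mathbf L(e)$ is the common kernel of the pencil. Pass to the quotient by it, so that $\mathbf L(e)\succ0$. The vectors $\mu(y)$ span the whole space, so a general one is nonzero in the quotient. Thus $h$ divides $\det\mathbf L$.

Suppose $\mathbf L(\xi)\succeq0$ for some $\xi\notin C$. Then $\mathbf L$ is positive definite where the segment $[e,\xi]$ crosses $\partial C$. This is impossible, since $h$ vanishes there. Finally, replace $\mathbf L$ by the associated real symmetric pencil of twice the size. ∎

**Convention on denominators.** Below we fix $y$ and give formulas for $f$ and $G=f^*Hf$. They involve rational functions on $Y$ that are regular at $y$, and their conjugates. We then multiply $f$ by a form $a\in\mathbb C[Y]$ with $a(y)\ne0$ that clears the denominators, and multiply $G$ by a high power of $|a|^2$. This produces a system and a field, and preserves positivity over $y$. We may replace $a$ by any multiple that does not vanish at $y$. The form $a$ never depends on $\xi$.

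## 6. Local fields away from $Z$

Write $z\wedge\xi$ for the column of $2\times2$ minors of $(z,\xi)$. At $P=(y,\omega)$ define an ideal
$$\mathcal N_P=\begin{cases}\mathcal O_P&\text{if }z(y)\ne p,\\ \big(A(\xi)^{1/2}w,\ z\wedge\xi\big)&\text{if }z(y)=p.\end{cases}$$
Here $A$ and $w$ are written in a real frame of $\mathcal E$ near $p$. The ideal does not depend on the frame. Indeed, for a real square matrix $g$ that is regular at $p$,
$$(g^TAg)(\xi)^{1/2}=O(\xi)A(\xi)^{1/2}g(\xi),\qquad g(\xi)\equiv g(z)\pmod{z\wedge\xi},\tag{4}$$
with $O(\xi)$ orthogonal.

**Proposition 6.1.** *For every $y\in Y$ there is a system $f^0_y$ with $(f^0_y)_P\subset\mathcal N_P$ for all $P$, and with equality over a neighbourhood of $y$. If $y\notin Z$, there is also a field that is $f_y^0$-positive at every point of $\{y\}\times\Omega$.*

*Proof.* Put $q=z(y)$.

**Nonreal $q$.** Take $f_y^0=z\wedge\xi$, and suppose $y\notin Z$. By (1), the real line through $q$ misses $\Delta$. So it lies in a real plane that misses $\Delta$. For a suitable $u\in V$, the field
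$$G=i\det(z,\bar z,u,\xi)$$
is therefore positive at $y$ for all $\xi\in C\setminus\{0\}$. Subtracting multiples of $\xi$ from the first two columns expresses $G$ as a Hermitian form in $z\wedge\xi$. Now apply $(\ast)$.

**Real $q$.** Choose a linear form that is positive on $C\setminus\{0\}$ and nonzero at $q$. Work in the corresponding affine chart, so that $z,\xi\in\mathbb C^3$. This rescales $\xi$ by a positive unit of $\mathfrak B$, which is harmless. Affine functions of $\xi$ correspond to linear forms on $V$.

Choose $D$ real sections of $\mathcal E$ on the chart minus $e$ that form a frame at $q$. The matrix $A$ of $\mathcal A$ on these sections is polynomial, and positive semidefinite on $\Delta$. Express $w$ in these sections and take
$$f_y^0=(f_1,f_2)=\big(A(\xi)^{1/2}w,\ z-\xi\big).$$
After clearing denominators, the assertions about ideals follow from (4), which does not require $g$ to be invertible.

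Assume $y\notin Z$. Consider the Kergin interpolant
$$\Lambda(z,z';\xi)=A(z)+\int_0^1DA\big(z+t(z'-z)\big)(\xi-z)\,dt.$$
It has real coefficients, is symmetric in $z,z'$, is affine in $\xi$, and equals $A(z)$ at $\xi=z$. Hence $G=w^*\Lambda(z,\bar z;\xi)w$ is a field. Taylor's formula gives
$$G=|f_1|^2+f_2^*Hf_2,\tag{5}$$
where $H$ is Hermitian and polynomial in $z,\bar z,w,\bar w,\xi$. Put $w_0=w(y)$. The value of $H$ at $y$ and $\xi=q$ is the form
$$H_0(\eta)=-\tfrac12w_0^*D^2A(q)(\eta,\bar\eta)w_0.$$

For a real skew-symmetric matrix $J$, the expression $f_2^*(iJ)f_2$ is affine in $\xi$ and is also a field. It vanishes at $y$ for all real $\xi$. We shall add such a field to $G$.

*Points with $p\ne q$.* Let $\ell$ be the line through $p$ and $q$. Then
$$G(P)=w_0^*DA(q)(p-q)w_0.$$
This number does not depend on the frame, because $A(q)w_0=0$. In the standard frame it equals $w_0^*L_\ell(p)w_0$. It is positive by (1), since $y\notin Z$. So $(\ast)$ applies, for every $J$.

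*Points with $p=q$.* Put $A_0=A(q)\succeq0$. From $A(z)w=0$ we obtain a relation
$$A(\xi)^{1/2}f_1+Mf_2=0,$$
where the value $M_0$ of $M$ at $P$ is given by $M_0\eta=DA(q)(\eta)w_0$. We may add any multiple of the squared norm of this relation to (5). By Finsler's lemma, it suffices to obtain positivity on the subspace $A_0^{1/2}f_1+M_0f_2=0$, where $f_1,f_2$ are now treated as free vectors.

Let $\mathcal T=\{\eta\in\mathbb C^3:M_0\eta\in\operatorname{im}A_0\}$. For $\eta\in\mathcal T$, choose $u$ with $A_0u+M_0\eta=0$, and put
$$Q(\eta)=H_0(\eta)+u^*A_0u.$$
This is a well-defined Hermitian form on $\mathcal T$. It is the minimum of $|f_1|^2+H_0(\eta)$ subject to $A_0^{1/2}f_1+M_0\eta=0$. So we need a $J$ such that $Q+iJ$ is positive definite on $\mathcal T$.

First let $\eta\in\mathcal T$ be real and nonzero. Along the line $\ell=\{q+t\eta\}$, the section $\nu(t)=w_0+tu$ satisfies
$$A\nu=O(t^2),\qquad \nu^*A\nu=-Q(\eta)t^2+O(t^3).$$
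In the standard frame, write $L_\ell=L_0+tL_1$ and $\nu=\nu_0+t\nu_1+\cdots$. These equations give
$$L_0\nu_0=0,\qquad L_0\nu_1+L_1\nu_0=0,\qquad Q(\eta)=\nu_1^*L_0\nu_1\ge0.$$
If $Q(\eta)=0$, then $L_1\nu_0=0$ and $y\in Z_\ell$. Hence $Q(\eta)>0$.

Extend $Q$ to a Hermitian form on $\mathbb C^3$, and cancel its imaginary part with a first choice of $J$. The resulting real form is positive definite on $\mathcal T\cap\bar{\mathcal T}$, the complexification of $\mathcal T\cap\mathbb R^3$. Let $\alpha_j$ be linear forms cutting out $\bar{\mathcal T}$. The Hermitian form
$$\sum_j\big(|\alpha_j(\eta)|^2-|\alpha_j(\bar\eta)|^2\big)$$
vanishes on real vectors, so it is of the type $iJ$. On $\mathcal T$ it is positive semidefinite with kernel $\mathcal T\cap\bar{\mathcal T}$. Adding a large multiple of it finishes the proof. ∎

## 7. Local fields along $Z$

Fix a contact line $\ell$. The matrix $L(\xi)$ is bounded and positive definite on $\Xi$. At points $P$ over $\theta^{-1}(\Theta)$, and in particular over $Z_\ell$, put
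$$\mathcal L_P=\big(L(\xi)^{1/2}v\big)\subset\mathcal O_P.$$

When working near a point $y$, we choose real coordinates $x$ with $\theta(y)$ finite. We abbreviate $s=s(\xi)$ and $x=x(\xi)$; note that $x\ne0$ on $\Xi$. Put
$$\lambda=x_2-\theta x_1.$$
Since $x_2(z)=\theta x_1(z)$, we have $\lambda\in(z\wedge\xi)$.

If $\beta\in\mathbb R[x,1/\delta]$ is homogeneous of degree one with denominator $\delta^r$, then polynomial division gives
$$\beta(x)-x_1\beta(1,\theta)=\lambda\,\frac{\beta_1(\theta;x)}{\delta(1,\theta)^r}.\tag{6}$$
Here $\beta_1$ is a polynomial in $\theta$ whose coefficients are elements of degree zero in $\mathbb R[x,1/\delta]$. These coefficients are bounded on $\Xi$, because $\delta$ has no real projective zeros.

**Proposition 7.1.** *For $y\in Z_\ell$ and $f=L(\xi)^{1/2}v$, there is a field that is $f$-positive at every point of $\{y\}\times\Omega$. Moreover, $\lambda\in\mathcal L_P$ at these points.*

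*Proof.* Put $k=v(y)\in K_\ell$. By Proposition 4.2(c), $k^*L(\xi)=x_1r_1+x_2r_2$ for constant rows $r_1,r_2$. The identity $L_\theta(z)v=0$ gives $(r_1+\theta r_2)v=0$, since $x_1(z)\not\equiv0$ on $Y$. Hence
$$k^*L(\xi)v=\lambda u,\qquad\text{where } u=r_2v.$$
The function $u$ does not depend on $\xi$. It is nonzero at $y$, because $k^*L(\xi)k>0$.

Since $k^*L(\xi)k=O(|x|)$, the vector $c=|x|^{-1/2}L(\xi)^{1/2}k$ is bounded on $\Xi$. We obtain
$$\lambda=|x|^{1/2}u^{-1}c^*f.\tag{7}$$
In particular, $\lambda\in\mathcal L_P$.

With $\varphi(\theta)=\Phi(1,\theta)$, define
$$\Lambda(\theta,\theta';\xi)=L_\ell(s)+x_1\varphi(\theta)+(x_2-\theta x_1)\frac{\varphi(\theta')-\varphi(\theta)}{\theta'-\theta}.$$
This is the linear pencil in $\xi$ that agrees with $L$ on $\Pi_\theta$ and on $\Pi_{\theta'}$. It is symmetric in $\theta,\theta'$ and regular across $\theta=\theta'$. So $G=v^*\Lambda(\theta,\bar\theta;\xi)v$ is a field. Polynomial division gives
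$$L(\xi)-\Lambda(\theta,\theta';\xi)=(x_2-\theta x_1)(x_2-\theta'x_1)\,\Psi(\theta,\theta';x).$$
The matrix $\Psi$ is homogeneous of degree $-1$ in $x$, and its denominator is a power of $\delta(x)\delta(1,\theta)\delta(1,\theta')$. So $|x|\Psi$ has coefficients that are bounded in $\xi$. Also $\Psi k=0$, because $\Phi(x)k$ is linear.

Using (7), we find
$$G=|f|^2-|\lambda|^2v^*\Psi v=f^*(I-\varepsilon\,cc^*)f,\qquad \varepsilon=|u|^{-2}|x|\,v^*\Psi(\theta,\bar\theta;x)v.$$
The real function $\varepsilon$ vanishes at $y$ for all $\xi$. Thus the middle matrix is $I$ at every point of $\{y\}\times\Omega$. ∎

It remains to compare the ideals $\mathcal L_P$ and $\mathcal N_P$. Let $\mathcal D\subset\mathcal O_Y$ be the pullback under $\theta$ of the ideal of $\{\delta=0\}$.

**Proposition 7.2.** *For all sufficiently large $r$:*

- **(a)** *$\mathcal D^r\cdot L(\xi)^{1/2}v\subset\mathcal N_P$ at every $P\in Y\times\Omega$.*
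- **(b)** *$I_{Z_\ell}^r\,\mathcal N_P\subset\mathcal L_P$ at every $P\in Z_\ell\times\Omega$.*

*Proof.* (a) For large $r$, the entries of $\mathcal D^rv$ are regular everywhere. This settles the points with $z(y)\ne p$.

For the other points, cover $\Delta\cap X$ by finitely many real affine open sets $U$, each contained in an affine chart and carrying a frame of $\mathcal E$. We arrange that either $U$ misses $\{\delta(x)=0\}$, or its frame extends the standard frame on $\ell\cap U$. The preimage of $U$ in $B$ is affine, so a real matrix $S$ as in (2) exists on all of it.

In the first case, $S$ is regular on $U$. In the second case, choose $S=I$ on $\ell\times\Theta$. Each entry of $S-I$ is then a sum of products $a(z)\beta(x(z))$, with $a$ regular on $U$ and $\beta$ as in (6). In both cases, when $z(y)=p\in U$, we obtain
$$\mathcal D^r\big(v-S(\xi)^Tw\big)\subset(z\wedge\xi),\tag{8}$$
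with $r$ independent of $P$. Here $S(\xi)$ is the value of $S$ at $(\xi,[x(\xi)])\in B$.

Since $\mathbb P^1(\mathbb R)\subset\Theta$, the matrices $S(\xi)$ and $R(\xi)$ are bounded for $\xi$ near $p$. Evaluating (2) at $\xi$ gives
$$\big(L^{1/2}S^TA^{-1/2}\big)\big(L^{1/2}S^TA^{-1/2}\big)^T=I-L^{1/2}RL^{1/2}.$$
Thus $L(\xi)^{1/2}S(\xi)^T$ is a bounded matrix times $A(\xi)^{1/2}$. Together with (8), this proves (a).

(b) We first show that, over $Z_\ell$,
$$\mathcal N_P\subset\mathcal L_P+(z\wedge\xi).\tag{9}$$
This is trivial if $z(y)\neq p$. Otherwise $p\in\ell$, and $S(\xi)\to I$ along $\omega$. Rewrite (2) as
$$A^{-1}=S^{-T}L^{-1}S^{-1}-S^{-T}RS^{-1}.$$
The preceding argument shows that $A(\xi)^{1/2}$ is a bounded matrix times $L(\xi)^{1/2}S(\xi)^T$. By Lemma 5.1, $\mathcal D$ is the unit ideal at $y$. So (8) gives (9).

On $\theta^{-1}(\Theta)$, consider the linear map
$$W:\Pi_\theta\to\mathbb C^D,\qquad W\eta=L_\theta(\eta)v.$$
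Its source has dimension three. It vanishes nowhere, by Proposition 4.2(a), and $Wz=0$. Let $\mathfrak a$ be the ideal sheaf generated by its $2\times2$ minors.

Put $\xi'=(s,x_1,\theta x_1)\in\Pi_\theta$. Since $\lambda\in\mathcal L_P$, equation (6) gives
$$\xi'\equiv\xi,\qquad W\xi'\equiv L(\xi)v\equiv0\pmod{\mathcal L_P}.$$
Let $n$ be the cross product of two rows of $W$. Then $n\wedge z\equiv n\wedge\xi'\equiv0$, and so
$$n_i(z_j\xi'_k-z_k\xi'_j)\equiv z_i(n_j\xi'_k-n_k\xi'_j)\equiv0.$$
Hence $\mathfrak a\cdot(z\wedge\xi)\subset\mathcal L_P$. By (9), $\mathfrak a\,\mathcal N_P\subset\mathcal L_P$.

By the Nullstellensatz, it now suffices to show that the zero set of $\mathfrak a$ equals $Z_\ell$ in a Zariski neighbourhood of $Z_\ell$. At a zero $y'$ of $\mathfrak a$, the kernel of $W$ is a projective line $m\subset X\cap\Pi_{\theta(y')}$ containing $z(y')$. We have $m=\ell$ exactly when $y'\in Z_\ell$.

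If $m\ne\ell$, then $v(y')\notin K_\ell$, but $v(y')$ is killed by $L_\ell$ at the point $m\cap\ell$. So this point is one of the finitely many zeros of $\det L'_\ell$. Since $X$ is not a cone, only finitely many lines $m$ occur. For each of them, the conditions $m\subset\Pi_\theta$ and $W|_m=0$ define a closed set. This set is disjoint from $Z_\ell$, because $W$ vanishes nowhere. This proves (b). ∎

## 8. Proof of the Theorem

By Proposition 6.1 and compactness, a concatenation $f^0$ of finitely many systems $f_y^0$ generates $\mathcal N_P$ at every $P$. By Lemma 2.1, we can choose one exponent $r$ for which Proposition 7.2 holds for all contact lines. Let $b_1,\dots,b_n\in\mathbb C[Y]$ be forms generating the ideal sheaf $I_Z^r$.

For $y\in Z_\ell$, let $G_y$ and $f_y=a\,L(\xi)^{1/2}v$ be the field and system of Proposition 7.1, where $a(y)\ne0$. By Lemma 5.1 and Proposition 7.2(a), we can choose $a$ so that

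- $(f_y)_P\subset\mathcal N_P$ everywhere;
- $(f_y)_P\subset I_Z^r\mathcal N_P$ over $Z\setminus Z_\ell$;
- $(f_y)_P\subset\mathcal L_P$ over $Z_\ell$, with equality over a neighbourhood of $y$.

Finitely many of these neighbourhoods cover $Z$. Let $f$ be the concatenation of the corresponding $f_y$ and of the systems $b_jf^0$. Proposition 7.2(b) gives
$$(f)_P=\mathcal N_P\ \text{ over }Y\setminus Z,\qquad (f)_P=\mathcal L_P\ \text{ over each }Z_\ell.$$
In particular, $f(P)\neq0$ whenever $y\notin Z$ and $z(y)\ne p$.

For $y\in Z$, the pair $(f_y,G_y)$ satisfies both conditions of Lemma 5.2. For $y\notin Z$, choose $j$ with $b_j(y)\neq0$. Take $f_y=b_jf_y^0$, and let $G_y$ be $|b_j|^2$ times the field of Proposition 6.1. This pair also satisfies both conditions. Lemma 5.2 now gives the required pencil. ∎
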